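# Tape reduction in time T log T / log log T, and a matching on-line lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hennie and Stearns proved in 1966 that two tapes can simulate $T$ steps of any multitape Turing machine, on-line, in time $O(T\log T)$. Paul proved in 1982 that on-line simulation of $k+1$ tapes by $k$ tapes requires time $\Omega(T(\log T)^{1/(k+1)})$. We close this gap by improving both bounds. For every $k\ge2$, the cost of simulating more than $k$ tapes on-line by $k$ tapes is
$$\Theta\!\left(\frac{T\log T}{\log\log T}\right).$$
The lower bound is an incompressibility argument, and it also holds for randomized and multihead simulators. The upper bound is deterministic and uses one tape and one pushdown store. It also saves a factor $\log\log T$ in universal simulation and in the general time hierarchy theorem.

## 1. Introduction

### 1.1 The problem

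A machine has a finite control, a read-only input, a write-only output, and a fixed number of one-dimensional work tapes or pushdown stores (stacks). Only this work storage is counted when we speak of tapes and heads. An input symbol is not visible until the machine asks to read it. If a step both reads and writes, it does so in that order.

A machine $S$ *simulates $M$ on-line in time $g$* if, on every input:

- $S$ performs the same input and output actions as $M$, in the same order; and
- for every $T$, it performs the actions of the first $T$ steps of $M$ within its own first $g(T)$ steps.

Accepting and rejecting count as output actions. The *tape reduction problem* asks how large $g$ must be when $S$ has fewer tapes than $M$.

### 1.2 Previous results

For a simulator with one tape, the answer is $\Theta(T^2)$ (see [10, 11]). For a simulator with $k\ge2$ tapes, the best previous bounds known to us are the following.

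- **Upper bound.** Hennie and Stearns [5] simulate any number of tapes by two tapes in time $O(T\log T)$. This is the source of the logarithmic factor in the standard universal machine and in the time hierarchy theorem. Pippenger and Fischer [16] showed that $\Theta(T\log T)$ is optimal for *oblivious* on-line simulators, whose head movements do not depend on the input.
- **Lower bound.** Aanderaa [1] proved that $k$ tapes cannot simulate $k+1$ tapes in real time. Paul, Seiferas and Simon [15] recast his proof in terms of Kolmogorov complexity. Paul [14] then proved the on-line lower bound $\Omega(T(\log T)^{1/(k+1)})$. See [3, 13] for extensions to other storage structures and to probabilistic simulators.

### 1.3 New results

Logarithms are binary. Put $f(T)=T\log T/\log\log T$ for $T\ge16$, and $f(T)=f(16)$ for smaller $T$. Implicit constants may depend on the machines.

Let $M_K$ be the following machine with $K$ binary stacks. In each step it reads a command $\mathrm{push}(a,0)$, $\mathrm{push}(a,1)$ or $\mathrm{pop}(a)$, where $1\le a\le K$, and executes it on stack $a$. It outputs the popped bit, or $0$ if nothing was popped. A simulator *succeeds* on a command sequence if it answers every command as $M_K$ does, before reading the next command.

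**Theorem 1 (lower bound).** Let $k\ge1$. For all large $n$ there is a distribution $\mathcal D_n$ on sequences of at most $n$ commands for $M_{k+1}$ with the following property. Let $S$ be a deterministic or randomized machine with $k$ heads in total on its work tapes. There is a constant $c>0$ such that
$$\Pr\big[S\text{ succeeds within } c\,f(n)\text{ steps}\big]=O\!\left(\frac{\log\log n}{\log n}\right),$$
where the probability is over $\mathcal D_n$ and the coins of $S$.

**Theorem 2 (upper bound).** Every deterministic multitape Turing machine can be simulated on-line in time $O(f(T))$ by a deterministic machine with one tape and one pushdown store. This holds for both one-way and two-way input.

A stack is a restricted tape, and a tape can be replaced by two stacks. The two theorems therefore settle the problem.

**Corollary 3.** For all fixed $K>k\ge2$, the optimal worst-case time for on-line simulation of $K$ tapes by $k$ tapes is $\Theta(T\log T/\log\log T)$. The same holds for $K$ stacks and $k$ stacks whenever $K>k\ge3$.

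Theorem 2 applies in particular to ordinary language recognition, and Section 4 gives two consequences. Theorem 1 concerns on-line simulation only.

### 1.4 Method and credit

The lower bound uses the incompressibility method as Jiang, Li and Vitányi [7] use it for Shellsort. The data movements of an algorithm describe its input, so on an incompressible input there must be many of them. Here the data movements are revisits of tape cells, the *overlap* of Aanderaa [1, 8, 15]. We sum them over a tree of time intervals, as in the information-transfer method of Pătraşcu and Demaine [12].

The new ingredient is a command sequence that perturbs the $k+1$ stack heights at $\Theta(\log n/\log\log n)$ scales at once. At each scale the perturbation has $k+1$ degrees of freedom, while the simulator's heads have only $k$. Unless the overlap at that scale is $\Omega(n)$, a few short tape segments describe far too much of the input.

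The upper bound shows that this is essentially the only obstruction. The vector of stack heights has bounded speed, so at most times and scales it moves almost in a straight line. The simulator guesses the line and arranges in advance the data it will need. A telescoping variance identity bounds the total cost of wrong guesses. Such identities are standard for martingales, and they underlie the prediction results of Drucker [2] and of Qiao and Valiant [17].

## 2. Proof of the lower bound

Put $K=k+1$. We write $C(x\mid y)$ for conditional Kolmogorov complexity [9]. We use only its definition and the fact that fewer than $2^{r+1}$ strings $x$ satisfy $C(x\mid y)<r$. Throughout this section, $n$ is sufficiently large in terms of $k$ and $S$.

### 2.1 The hard inputs

Define
$$d=\left\lfloor\frac{\log n}{3(4K+1)\log\log n}\right\rfloor,\qquad m=d^{4K},\qquad R=dm.$$
Then $R^d=2^{(4K+1)d\log d}\le n^{1/3}$. Define also
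$$b_0=\left\lfloor\frac{n}{4KR^d}\right\rfloor,\qquad b_i=b_0R^i,\qquad N=b_d.$$
Thus $b_0=\Omega(n^{2/3})$ and $n/(8K)\le N\le n/(4K)$. In particular, $dN=\Theta(f(n))$.

Take the complete ordered $R$-ary tree of height $d$, with leaves at height $0$. Give each node of height $i$ the *weight* $b_i$. The nodes of any one height have total weight $N$.

A *schedule* $\sigma$ assigns to each internal node $I$ a label $s(I)\in\{0,\dots,m-1\}^K$. It determines a sequence of commands for each node:

- A leaf pops $b_0$ bits from each of the stacks $1,\dots,K$ in turn.
- A node $I$ of height $i+1$ first pops $s_a(I)\,b_i$ bits from stack $a$, for $a=1,\dots,K$. It then executes the sequences of its $R$ children in order.

A node of height $i$ pops at least $b_i$ bits from each stack. The number of bits that the root pops from each stack is at most
$$N+\sum_{i=0}^{d-1}\frac{N}{b_{i+1}}\,m\,b_i=N+\frac{dmN}{R}=2N.$$

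Let $x=x_1\cdots x_K$, where each $x_a$ has $2N$ bits. The input associated with $(x,\sigma)$ first pushes each $x_a$ onto stack $a$, with its first bit ending on top. It then executes the sequence of the root. This input has at most $4KN\le n$ commands.

The distribution $\mathcal D_n$ is obtained by choosing $x$ and $\sigma$ uniformly and independently.

### 2.2 Overlap

In one step, $S$ reads and may rewrite the cells under its heads, and then moves each head by at most one cell. We say that the step *scans* the cells it reads. Heads on a common tape may detect when they coincide. Let $\gamma\ge1$ be an integer such that each tape symbol has a $\gamma$-bit code.

Let $\rho\in\{0,1\}^{dN}$ be the coins for the first $dN$ steps, one per step. Call the run on $(x,\sigma,\rho)$ *fast* if it succeeds within $dN$ steps.

In a fast run, the *steps of a node $J$* extend from the step that reads its first command through the step that answers its last command. Let $t(J)$ be their number. These time intervals are nested or disjoint, according to the tree.

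For a node $J$ with parent $I$, define:

- $V(J)$, the set of cells scanned in the steps of $J$;
- $U(J)$, the set of cells scanned in those steps of $I$ that precede the steps of $J$;
- $w(J)=|V(J)\cap U(J)|$, the *overlap* of $J$.

Each of $V(J)$ and $U(J)$ is a union of at most $k$ tape intervals. Hence their intersection is a union of at most $k^2$ intervals.

**Lemma 4.** In a fast run that succeeds within $t$ steps, $\sum_J w(J)\le kt$, where the sum is over all non-root nodes.

*Proof.* Map each pair $(J,z)$ with $z\in V(J)\cap U(J)$ to $(r,z)$, where $r$ is the first step of $J$ that scans $z$. There are at most $kt$ possible images, so it suffices to show that the map is injective.

Suppose $(J,z)$ and $(J',z)$ have the same image $(r,z)$, with $J\ne J'$. Both nodes contain step $r$, so we may assume that $J'$ is a proper descendant of $J$. Then all steps of the parent of $J'$ are steps of $J$. Since $z\in U(J')$, some step of $J$ before $r$ scans $z$. This contradicts the choice of $r$. ∎

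### 2.3 The compression argument

Let $J$ be a node of weight $b$ with parent $I$. Call $J$ *cheap* if the run is fast and
$$t(J)\le d^2b,\qquad t(I)\le d^2Rb,\qquad w(J)\le\frac{b}{2\gamma}.\tag{1}$$

**Lemma 5.** Fix $\rho$ and $x$ with
$$C(x\mid n,\rho)\ge|x|-\log n.\tag{2}$$
Fix a node $J$ with parent $I$, and fix all labels except $s=s(I)$. Then $J$ is cheap for at most a $3^k/d$ fraction of the $m^K$ values of $s$.

*Proof.* Let $b$ be the weight of $J$. Call $s$ cheap if it makes $J$ cheap, and assume that some $s$ is cheap.

The commands preceding $I$ do not depend on $s$. Hence the configuration $\mathcal C$ of $S$ just before the first step of $I$ does not depend on $s$. Let $z_h$ be the position of head $h$ in $\mathcal C$.

*Classifying the labels.* For a cheap $s$, let $y_h(s)$ be the position of head $h$ just before the first step of $J$. By (1), $|y_h(s)-z_h|\le d^2Rb$. Classify $s$ by the $k$ integers
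$$g_h=\left\lfloor\frac{y_h(s)-z_h}{d^2b}\right\rfloor\in[-R,R].$$
There are at most $(3R)^k$ classes.

Put $q=d^3$. We claim that each class has at most $q^K$ members. This implies the lemma, because
$$\frac{(3R)^kq^K}{m^K}=\frac{3^kd^{k}d^{3K}}{m}=\frac{3^k}{d}.$$

Suppose that some class has more than $q^K$ members. Then some coordinate $a$ takes more than $q$ values in the class. Choose $q$ members whose $a$-th coordinates are distinct.

For each chosen label we have $t(J)\le d^2b$. So during $J$, head $h$ scans only cells in the interval
$$\big[\,z_h+(g_h-1)d^2b,\ \ z_h+(g_h+2)d^2b\,\big).$$
Let $G$ be the union of these $k$ intervals. It is the same set for all $q$ labels, and $|G|\le3kd^2b$.

*What the answers reveal.* The number of bits popped from stack $a$ before $J$ has the form $e+s_ab$, where $e$ is determined by $J$, $a$ and the fixed labels. Since the run succeeds, the answers to the first $b$ commands $\mathrm{pop}(a)$ in $J$ are the bits of $x_a$ in positions
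$$e+s_ab+1,\ \dots,\ e+(s_a+1)b.$$
The $q$ chosen labels thus give $q$ disjoint blocks of $x$, each of length $b$.

*The description.* Given $n$ and $\rho$, we describe $x$ as follows. All numbers are written in fields of a fixed width $O(\log n)$, and they determine the lengths of the other fields.

1. The machine $S$, the node $J$, the index $a$, the fixed labels, and the endpoints of the intervals forming $G$. The tree has at most $n^{1/3}$ internal nodes, so this takes $O(n^{1/3}\log n)$ bits.
2. The contents of $G$ in $\mathcal C$. This takes at most $3k\gamma d^2b$ bits.
3. For each chosen label $s$, the label itself and the following data at the start of $J$ in its run: the time, the state, the head positions, and the endpoints and contents of the intervals forming $V(J)\cap U(J)$. Each cell is listed once. By (1), this takes at most $b/2+O(\log n)$ bits per label.
4. The $|x|-qb$ bits of $x$ outside the $q$ blocks.

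*Decoding.* For each chosen $s$, fill $G$ with the contents from item 2, and overwrite $V(J)\cap U(J)$ with the contents from item 3. A cell of $V(J)\setminus U(J)$ was not scanned between $\mathcal C$ and the start of $J$, so it is unchanged. Hence every cell of $V(J)\subseteq G$ now has its true contents at the start of $J$.

The commands of $J$ are known from the labels. The coins are known from $\rho$ and the recorded time. So we can replay the steps of $J$ and read the block from the answers. The $q$ blocks and item 4 together give $x$.

It follows that
$$C(x\mid n,\rho)\le|x|-\tfrac12d^3b+3k\gamma d^2b+O(n^{1/3}\log n).$$
Since $d\to\infty$ and $b\ge b_0=\Omega(n^{2/3})$, this contradicts (2). ∎

### 2.4 Proof of Theorem 1

Fix $\rho$. Condition (2) fails for at most a $2/n$ fraction of all $x$. Fix an $x$ that satisfies it.

Let $Z$ be the total weight of the cheap nodes. The non-root nodes have total weight $dN$, so Lemma 5 gives $\mathbb E_\sigma Z\le3^kN$. By Markov's inequality,
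$$\Pr_\sigma[Z>dN/4]\le4\cdot3^k/d.$$

Now consider a fast run with $Z\le dN/4$. The nodes of one height have disjoint time intervals, of total length at most $dN$. So at each height, the nodes whose duration exceeds $d^2$ times their weight have total weight at most $N/d$.

Summing over heights, the non-root nodes that violate the first inequality of (1) have total weight at most $N$. The same holds for the second inequality, because the weight of a parent equals the total weight of its children.

Hence the nodes that violate the third inequality have total weight at least
$$dN-dN/4-2N\ge dN/2.$$
This gives $\sum_Jw(J)\ge dN/(4\gamma)$. By Lemma 4, the run takes at least $dN/(4k\gamma)$ steps.

Every run that succeeds in fewer than $dN/(4k\gamma)$ steps is fast. The probability of such a run is therefore at most $2/n+4\cdot3^k/d$, for every $\rho$. Since $dN=\Theta(f(n))$ and $d=\Theta(\log n/\log\log n)$, Theorem 1 follows. ∎

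## 3. Proof of the upper bound

### 3.1 Normal form

Replace each work tape of the simulated machine $M$ by two stacks. We may then assume that:

- $M$ has $K$ stacks, each initially an infinite string of blanks;
- each step inspects the top symbol of every stack and replaces it by a string of length $0$, $1$ or $2$.

Stack contents are written top first. For the analysis, a halted machine continues with idle steps.

The simulator keeps the state of $M$ in its finite control. It executes each step of $M$ exactly once, in order, and performs the input and output actions of that step at that moment. So the simulation is on-line, and the only task is to bring the stack symbols to the right place cheaply. Below, "stack" refers to $M$, while "the tape" and "the pushdown" refer to the simulator.

### 3.2 The recursive procedure

Let $R\ge2$ be an integer, unrelated to the parameter of Section 2. It is data for the procedure. Neither the finite control, the alphabets, nor any implicit constant depends on it.

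For $\ell\in\{R,R^2,\dots\}$, the procedure $\mathrm{Run}(\ell)$ receives the top $\ell$ symbols $X_1,\dots,X_K$ of the stacks. It executes the next $\ell$ steps of $M$, which inspect no deeper symbols. It returns the strings $Y_1,\dots,Y_K$ that replace these prefixes. Its *displacement* is
$$v=(|Y_a|-\ell)_{a=1}^K\in[-\ell,\ell]^K.$$
To measure lengths, the procedure also receives the *ruler* $1^R\#1^{R^2}\#\cdots\#1^\ell$, of length $O(\ell)$.

If $\ell=R$, the procedure executes the $R$ steps directly on the strings $X_a$.

Otherwise let $b=\ell/R$, so that $b\ge R$. A *round on strings $Z_1,\dots,Z_K$* removes the first $b$ symbols of each $Z_a$, calls $\mathrm{Run}(b)$ on these prefixes, and prepends the returned strings. The procedure performs $R$ rounds, as follows. The symbol $\bot$ is padding.

1. **Observe.** Set $A_a=X_a\bot^{3b}$. Perform round 1 on the strings $A_a$, and let $u$ be its displacement. Call stack $a$ *growing* if $u_a\ge0$, and *shrinking* otherwise.

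2. **Prepare.** Remove the first $3b$ symbols of each $A_a$. They form the *buffer* $B_a$. For each shrinking $a$, remove the next $(R-1)|u_a|$ symbols of $A_a$ and cut them into consecutive pieces $P_{a,2},\dots,P_{a,R}$ of length $|u_a|$. For growing $a$ these pieces are empty. *Packet $j$* is the tuple $(P_{a,j})_a$. Put the packets on the pushdown in order, with packet 2 on top.

3. **Follow the prediction.** For $j=2,\dots,R$:
   - Perform round $j$ on the buffers.
   - Pop packet $j$, and append $P_{a,j}$ to the end of $B_a$ for every $a$.
   - For each growing $a$, remove the last $u_a$ symbols of $B_a$ and call them $E_{a,j}$. For shrinking $a$, let $E_{a,j}$ be empty. Append the *record* $(E_{a,j})_a$ to a *log*.
   - If some $|B_a|$ now lies outside $[2b,4b]$, declare this call of $\mathrm{Run}(\ell)$ *irregular* and leave the loop.

4. **Reassemble.** Let $j$ be the last round performed. Remove the unused packets from the pushdown, and replace each $A_a$ by
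$$B_a\;E_{a,j}E_{a,j-1}\cdots E_{a,2}\;P_{a,j+1}\cdots P_{a,R}\;A_a.\tag{3}$$

5. **Finish.** Perform the remaining $R-j$ rounds on the strings $A_a$. Delete the suffixes $\bot^{3b}$ and return the resulting strings.

**Lemma 6.** The procedure is well defined and correct. Let $v_j$ be the displacement of round $j$, so that $v_1=u$. At the end of iteration $j$ of step 3,
$$|B_a|=3b+\sum_{i=2}^{j}(v_{i,a}-v_{1,a}).\tag{4}$$

*Proof.* We use induction on $\ell$. The case $\ell=R$ is immediate.

After round 1 we have $|A_a|\ge3b+(R-1)b$ and $|u_a|\le b$, so step 2 is possible. Each iteration of step 3 starts with $|B_a|\ge2b$. So its round is possible, and it leaves $|B_a|\ge b\ge|u_a|$, which allows the removal of $E_{a,j}$. The round changes $|B_a|$ by $v_{j,a}$, and the packet or record changes it by $-u_a$. This gives (4).

Let $W_a$ be the string into which $M$ has transformed $X_a$ so far. In steps 1 and 5 we maintain $A_a=W_a\bot^{3b}$. After step 2 (taking $j=1$), and after each iteration $j$ of step 3, we maintain that the string (3) equals $W_a\bot^{3b}$.

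Before any round, $|W_a|\ge\ell-(R-1)b=b$. So the recursive call receives the true top $b$ symbols of each stack, and by induction it updates them correctly. For each $a$, either all the $P_{a,j}$ or all the $E_{a,j}$ are empty. Hence appending a piece to a buffer, or moving a suffix of a buffer to the log, does not change the concatenation (3). The invariants are preserved, and step 5 returns the correct strings. ∎

### 3.3 Implementation

The *local cost* of a call is its running time, excluding its recursive calls.

**Lemma 7.** The procedure can be implemented with one tape and one pushdown so that the local cost is:

- $O(R^2)$ if $\ell=R$;
- $O(\ell)$ if $\ell>R$ and the call is not irregular;
- $O(R\ell)$ if the call is irregular.

*Proof.* The tape holds one contiguous frame for each active call, in order of nesting, with blanks to the right. A call begins with its arguments at the right end of the used tape and the head there. It ends with its results in their place, and it never visits earlier frames. It uses the pushdown only above a marker of its own, and it leaves the pushdown as it found it. The return address is one of finitely many symbols and is stored in the frame.

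*Basic operations.* A delimited string of length $O(r)$ can be copied or moved a distance $O(r)$, in either orientation, in time $O(r)$: push it above a temporary marker, walk, and pop it. So suppose that the last $O(r)$ used cells hold a bounded number of delimited strings. On these strings, each of the following takes time $O(r)$:

- copying, deleting, reversing, reordering or concatenating;
- writing strings on parallel tracks, or extracting a track;
- comparing lengths, or adding and subtracting unary numbers;
- cutting off a prefix or suffix whose length is given in unary.

For the last two kinds of operation, put one operand on the pushdown and pop it while scanning the other.

The frame of $\mathrm{Run}(\ell)$ always has length $O(\ell)$. Hence the base case costs $O(R)$ per simulated step. Likewise step 1, each round of step 5, and the final cleanup have local cost $O(\ell)$. Step 5 contains no rounds unless the call is irregular. It remains to implement steps 2–4 at local cost $O(\ell)$.

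*Format.* A packet or record occupies a *slot* of $b$ cells with $K$ tracks, followed by a delimiter. Track $a$ holds the piece for stack $a$, followed by filler symbols distinct from $\bot$ and from the symbols of $M$. Each piece $E_{a,j}$ is stored reversed.

*Step 2.* Build one empty slot in which the first $|u_a|$ cells of track $a$ are marked, for each shrinking $a$. Extend it to $R-1$ consecutive copies. Each copy is made from the adjacent one, while a unary counter of length at most $R\le b$ is carried along. This costs $O(b)$ per slot.

For each shrinking $a$, sweep over the slots once to count the marks on track $a$ in unary on the pushdown. Cut that many symbols from the front of $A_a$, from which the buffer has already been removed. Push this string with its first symbol on top. Then sweep over the slots from left to right, popping one symbol into each marked cell of track $a$.

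Finally, push all slots from right to left and erase them from the tape. There are $O(K)$ sweeps and basic operations, so step 2 costs $O(\ell)$.

*Step 3.* Arrange the frame as
$$[\,A_1,\dots,A_K,\ \text{ruler for }\ell\,]\quad[\,\text{log}\,]\quad[\,\text{active part}\,].$$
The active part holds the buffers, the vector $u$ in signed unary, the number of remaining rounds in unary, and the ruler for $b$. Buffers never exceed length $6b$, and $R\le b$. So the active part has length $O(b)$.

The arguments of a recursive call are written immediately to the right of the active part, and the results appear there. When that call returns, the next packet is again on top of the pushdown, and it is popped to the right end of the tape. To append a record to the log, shift the active part right by $b+1$ cells and write the record in the gap.

An iteration therefore consists of its recursive call and a bounded number of basic operations on the last $O(b)$ used cells. It never traverses the old log or the strings $A_a$. All iterations together have local cost $O(Rb)=O(\ell)$.

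*Step 4.* Pop the unused packets onto the tape. For each $a$, sweep over them and collect the non-filler symbols of track $a$ on the pushdown. Writing these back produces $P_{a,j+1}\cdots P_{a,R}$.

The non-filler symbols on track $a$ of the log spell the reversal of $E_{a,j}\cdots E_{a,2}$, so the same method produces that string. Forming (3) takes a bounded number of further basic operations. The cost is $O(\ell)$. ∎

### 3.4 Irregular calls are rare

Consider the recursion tree of a call $\mathrm{Run}(N)$, where $N$ is a power of $R$. For a call $I$ in this tree, let $\ell(I)$ be its length parameter and $v(I)$ its displacement. The point of the next bound is that it does not depend on the depth of the tree.

**Lemma 8.** $\displaystyle\sum_{I\text{ irregular}}\ell(I)\le2KR^3N.$

*Proof.* Define
$$\Phi(I)=\frac{\|v(I)\|^2}{\ell(I)},$$
where the norm is Euclidean. Then $0\le\Phi(I)\le K\ell(I)$.

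Let $I$ be an internal call with children $I_1,\dots,I_R$, of length $b=\ell(I)/R$ and with displacements $v_1,\dots,v_R$. Let $\bar v$ be the mean of these vectors. Since $v(I)=R\bar v$,
$$\Delta(I):=\sum_{j=1}^R\Phi(I_j)-\Phi(I)=\frac1b\sum_{j=1}^R\|v_j-\bar v\|^2\ge0.$$
The sum over all internal calls telescopes:
$$\sum_I\Delta(I)=\sum_{J\text{ leaf}}\Phi(J)-\Phi(\text{root})\le KN.\tag{5}$$

Suppose that $I$ is irregular. By (4), there are $a$ and $j\le R$ with
$$\Big|\sum_{i=2}^j(v_{i,a}-v_{1,a})\Big|>b.$$
Hence $\|v_i-v_1\|>b/R$ for some $i\ge2$. It follows that
$$\Delta(I)\ge\frac{\|v_i-\bar v\|^2+\|v_1-\bar v\|^2}{b}\ge\frac{\|v_i-v_1\|^2}{2b}>\frac{b}{2R^2}=\frac{\ell(I)}{2R^3}.$$
Summing over irregular calls and using (5) proves the lemma. ∎

**Lemma 9.** $\mathrm{Run}(N)$ takes time $O(N\log_RN+R^4N)$.

*Proof.* Apply Lemma 7. The $N/R$ leaves cost $O(RN)$ in total. There are $\log_RN$ levels, and on each level the internal calls that are not irregular cost $O(N)$. By Lemma 8, all irregular calls together cost $O(R\cdot R^3N)$. ∎

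### 3.5 Proof of Theorem 2

The simulator does not know $T$, so it works in phases $p=1,2,\dots$. Between phases, its tape holds a finite prefix of each stack, below which that stack is blank.

In phase $p$, it appends $2^p$ blanks to each prefix and sets
$$R=\max\{2,\lfloor p^{1/5}\rfloor\}.$$
Let $N$ be the largest power of $R$ with $N\le2^p$. We have $N\ge R$, because $R\le2^p$. The simulator builds the ruler for $N$. It then performs $r=\lfloor2^p/N\rfloor<R$ rounds on the stored prefixes, each of which calls $\mathrm{Run}(N)$.

The phase executes $rN$ steps of $M$, and $2^{p-1}<rN\le2^p$. So the stored prefixes are long enough for every round, and their length is $O(2^p)$.

Computing $R$ takes time polynomial in $p$. Building the ruler by repeated $R$-fold concatenation, counting the rounds, and cutting and prepending strings together take time $O(R^22^p)$. By Lemma 9, the whole phase costs
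$$O\!\left(2^p\Big(\frac{p}{\log R}+R^4\Big)\right)=O\!\left(\frac{2^p\,p}{\log(p+1)}\right).$$
The total cost of phases $1,\dots,p$ has the same order.

If step $T$ of $M$ falls in phase $p\ge2$, then phase $p-1$ has been completed, so $T>2^{p-2}$. Therefore step $T$ is executed within $O(f(T))$ steps of the simulator. ∎

**Remark.** Under the convention that an input of length $n$ is initially written on a work tape, treat it as the initial contents of one stack, and begin with the first phase $p$ such that $2^p\ge n$. This gives a machine with two tapes in total and running time $O(f(T+n))$.

## 4. Universal simulation and the time hierarchy

One fixed multitape machine can interpret any machine $S$ with two work tapes, at a cost per step that depends only on $S$. It keeps the two work tapes of $S$ in binary block code on two of its own tapes, and it keeps the transition table and state on further tapes. The construction in Section 3 is effective, so we obtain the following.

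**Corollary 10.** There is a universal multitape machine that, given the code of a deterministic multitape machine $M$ and an input for $M$ on separate tapes, simulates $T$ steps of $M$ in time at most $c_Mf(T)$. The constant $c_M$ depends only on $M$.

Let $\mathrm{DTIME}(t)$ be the class of languages decided in time $O(t(n))$ by deterministic multitape machines. Call $t$ time-constructible if $1^{t(n)}$ can be computed from $1^n$ in time $O(t(n))$.

**Corollary 11.** Let $t_1(n)\ge n$, and let $t_2$ be time-constructible. If
$$\frac{t_1(n)\log t_1(n)}{\log\log t_1(n)}=o(t_2(n)),$$
then $\mathrm{DTIME}(t_1)\subsetneq\mathrm{DTIME}(t_2)$.

*Proof.* The inclusion is clear. Fix a prefix-free encoding $\langle S\rangle$ of machines with two work tapes. On an input $y$ of length $n$, a machine $D$ first constructs a clock of length $t_2(n)$. For at most that many of its own steps, it parses $y$ as $\langle S\rangle0^j$ and interprets $S$ on $y$. It accepts exactly when this finishes and $S$ rejects. Thus $L(D)\in\mathrm{DTIME}(t_2)$.

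Suppose that $L(D)\in\mathrm{DTIME}(t_1)$. By Theorem 2, some machine $S$ with two work tapes decides $L(D)$ in time $O(f(t_1(n)))=o(t_2(n))$. For large $j$, the interpretation of $S$ on $\langle S\rangle0^j$ finishes in time. Then $D$ and $S$ disagree on this input, a contradiction. ∎

The classical hypothesis is $t_1\log t_1=o(t_2)$ [5]. Finer separations were already known for a fixed number of tapes [4] and, by padding, for particular well-behaved time bounds (see [6]). Corollary 11 improves the general statement, which has neither restriction.

## References

1. S. O. Aanderaa. On $k$-tape versus $(k-1)$-tape real time computation. In *Complexity of Computation*, SIAM–AMS Proceedings 7 (1974), 75–96.
2. A. Drucker. High-confidence predictions under adversarial uncertainty. *ACM Transactions on Computation Theory* 5(3) (2013).
3. P. Ďuriš, Z. Galil, W. Paul and R. Reischuk. Two nonlinear lower bounds for on-line computations. *Information and Control* 60 (1984), 1–11.
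4. M. Fürer. The tight deterministic time hierarchy. *Proc. 14th STOC* (1982), 8–16.
5. F. C. Hennie and R. E. Stearns. Two-tape simulation of multitape Turing machines. *Journal of the ACM* 13 (1966), 533–546.
6. J. E. Hopcroft and J. D. Ullman. *Introduction to Automata Theory, Languages, and Computation*, Chapter 12. Addison-Wesley, 1979.
7. T. Jiang, M. Li and P. Vitányi. Average-case complexity of Shellsort. arXiv preprint, January 1999.
8. T. Jiang, J. I. Seiferas and P. M. B. Vitányi. Two heads are better than two tapes. *Journal of the ACM* 44 (1997), 237–256.
9. M. Li and P. M. B. Vitányi. *An Introduction to Kolmogorov Complexity and Its Applications*, 2nd edition. Springer, 1997.
10. M. Li and P. M. B. Vitányi. Tape versus queue and stacks: the lower bounds. *Information and Computation* 78 (1988), 56–85.
11. W. Maass. Combinatorial lower bound arguments for deterministic and nondeterministic Turing machines. *Transactions of the AMS* 292 (1985), 675–693.
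12. M. Pătraşcu and E. D. Demaine. Logarithmic lower bounds in the cell-probe model. *SIAM Journal on Computing* 35 (2006), 932–963.
13. R. Paturi, J. I. Seiferas, J. Simon and R. E. Newman-Wolfe. Milking the Aanderaa argument. *Information and Computation* 88 (1990), 88–104.
14. W. J. Paul. On-line simulation of $k+1$ tapes by $k$ tapes requires nonlinear time. *Information and Control* 53 (1982), 1–8.
15. W. J. Paul, J. I. Seiferas and J. Simon. An information-theoretic approach to time bounds for on-line computation. *Journal of Computer and System Sciences* 23 (1981), 108–126.
16. N. Pippenger and M. J. Fischer. Relations among complexity measures. *Journal of the ACM* 26 (1979), 361–381.
17. M. Qiao and G. Valiant. A theory of selective prediction. *Proc. 32nd COLT* (2019).
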